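\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[left=1.3in,right=1.3in,top=1.2in,bottom=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\sphe}{\mathbb{S}}
\newcommand{\Sf}{\mathcal{S}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\cl}{\mathrm{c}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inner}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
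\DeclareMathOperator{\lk}{lk}

\begin{document}
\title[The Bonnet problem for embedded surfaces in $\mathbb S^3$]{A metric-mean curvature rigidity theorem for embedded surfaces in the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use a Dirac operator to answer the global Bonnet problem for embedded surfaces in the round three-sphere. Two isotopic embeddings of a closed surface with the same metric and the same mean curvature are congruent, with no assumption on the genus or on the sign of the mean curvature. Without a topological hypothesis this fails: there are real analytic Bonnet pairs of embedded tori. The proof solves a Dirac equation on both sides of the surface and yields an inequality for its Seifert form. The same inequality extends Alexandrov's theorem to surfaces that cross the ideal boundary of hyperbolic space.
\end{abstract}
\maketitle

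\section{Introduction}

The question of whether a surface is determined by its metric and its mean curvature goes back to Bonnet. Two noncongruent immersions that share these data are called a \emph{Bonnet pair}. Lawson and Tribuzy \cite{LT} showed that, in any three-dimensional space form, a closed surface with given metric and given nonconstant mean curvature has at most two immersions, and only one if it is a sphere. They left open whether closed Bonnet pairs exist. This is the global Bonnet problem. Bobenko--Hoffmann--Sageman-Furnas \cite{BHS} constructed a Bonnet pair of immersed tori in $\R^3$, building on the quaternionic description of Kamberov--Pedit--Pinkall \cite{KPP}. An approach to higher genus through constant mean curvature surfaces is proposed in \cite{MF}.

It is natural to ask what changes when the surfaces are embedded. Uniqueness has been proved under further geometric hypotheses, for example by Jensen--Musso--Nicolodi \cite{JMN} for isothermic or totally nonisothermic surfaces, and by Li--Miao--Wang \cite{LMW} for star-shaped hypersurfaces. The spinorial methods of Hijazi--Montiel--Zhang \cite{HMZ} and Hijazi--Montiel \cite{HM} use the domain bounded by the surface, and they require a sign on the mean curvature. In the sphere there is a further obstacle: the analogue of the positive mass theorem is false, by Brendle--Marques--Neves \cite{BMN}.

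In this paper, we answer the question for arbitrary closed embedded surfaces in $\sphe^3$. The answer involves the Seifert form $\Sf_f$ of an embedding $f\colon\Sigma\to\sphe^3$. This is the quadratic form on $H^1(\Sigma;\R)$ that records the linking number of a cycle with its push-off; see Section \ref{subsec:seifert}. Our main result is as follows.

\begin{theorem}\label{thm:main}
Let $\Sigma$ be a closed connected oriented surface. Let $f_1,f_2\colon\Sigma\to\sphe^3$ be smooth embeddings with the same induced metric and the same mean curvature function. Assume that one of the following conditions holds:
\begin{enumerate}[label=$(\roman*)$]
\item $f_1$ and $f_2$ are isotopic.
\item The form $\Sf_{f_1}-\Sf_{f_2}$ is semidefinite and takes even values on integral classes.
\end{enumerate}
Then $f_1=R\circ f_2$ for some $R\in SO(4)$.
\end{theorem}

In particular, along any isometric deformation of a closed embedded surface in $\sphe^3$, the mean curvature determines the surface. Some topological hypothesis is necessary.

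\begin{theorem}\label{thm:examples}
There are real analytic embeddings $f_1,f_2$ of a torus in $\sphe^3$, with the same induced metric and the same nonconstant mean curvature, such that $f_1\neq R\circ f_2$ for all $R\in O(4)$.
\end{theorem}

Thus embedded Bonnet pairs exist in $\sphe^3$, but their two members are never isotopic.

The proof of Theorem \ref{thm:main} shares with the work of Jovanovic--Wang \cite{JW} the idea of extending a boundary spinor harmonically, which goes back to Witten \cite{Witten}. To prove a scalar-mean comparison theorem without computing an index, they argue by dichotomy. Either the Dirac operator has a kernel, which consists of parallel spinors, or a harmonic spinor on the boundary can be continued harmonically to the interior. In the second case the boundary Dirac equation removes the boundary term. A Bonnet pair also supplies a solution of a boundary Dirac equation, but two difficulties arise.
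\begin{enumerate}[label=(\alph*)]
\item \emph{Sign}: a boundary value problem on one side of $\Sigma$ leaves a term that involves the mean curvature, which has no sign.
\item \emph{Curvature}: the curvature of $\sphe^3$ produces a further term, which does not vanish.
\end{enumerate}

We deal with (a) by solving the Dirac equation on both sides at once, with the boundary spinor as the jump. Matching spinors across a hypersurface is familiar from the positive mass theorem with corners \cite{ST}. For (b), we show that the remaining term is topological, up to a helicity integral that is controlled by the spectral gap of the curl operator on $\sphe^3$. This leads to the following inequality, in which $\sphe^3$ is viewed as the set of unit quaternions.

\begin{theorem}\label{thm:period-intro}
Let $f\colon\Sigma\to\sphe^3\subset\HH$ be an embedding of a closed connected oriented surface. Let $\xi\not\equiv0$ be a closed $\HH$-valued $1$-form on $\Sigma$ with $df\wedge\xi=0$. Then $f\xi$ is closed, and
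\[
\Sf_f(\xi)>\Sf_f(f\xi).
\]
\end{theorem}

Applied to the two members of a Bonnet pair, this inequality gives opposite signs for one and the same cohomology class, and Theorem \ref{thm:main} follows.

The inequality has other uses. The complement of an equator in $\sphe^3$ is conformal to two copies of hyperbolic space. Babich--Bobenko \cite{BB} found Willmore tori that cross the equator and are minimal in both copies. Heller--Heller--Ndiaye \cite{HHN} classified the isothermic constrained Willmore tori of energy below $8\pi$, and no torus of this kind is among them. We exclude all embedded ones, in every genus and with no bound on the energy. Surfaces that miss the equator are covered by Alexandrov's theorem \cite{Alex}.

\begin{theorem}\label{thm:alex-intro}
Let $\Sigma\subset\sphe^3$ be a closed connected embedded surface with unit normal $N$ and mean curvature $H$. Let $e\in\R^4$ be a unit vector and put $u=\inner{\cdot,e}$. Suppose that $\Sigma$ is transverse to the equator $\{u=0\}$ and that its hyperbolic mean curvature $uH-2\inner{N,e}$ is constant. Then $\Sigma$ is a round sphere.
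\end{theorem}

Section \ref{sec:setup} fixes notation, defines the Seifert form and attaches a boundary spinor to a Bonnet pair. Section \ref{sec:dirac} solves the Dirac equation with a prescribed jump. Theorems \ref{thm:period-intro} and \ref{thm:main} are proved in Section \ref{sec:rigidity}, and Theorem \ref{thm:examples} in Section \ref{sec:examples}. Section \ref{sec:applications} contains the proof of Theorem \ref{thm:alex-intro} and a consequence for Willmore surfaces.

\section{Embedded surfaces in the three-sphere}\label{sec:setup}

Throughout, $\Sigma$ is a closed connected oriented surface.

\subsection{Geometric setup}
Let $\qi_1,\qi_2,\qi_3$ be the imaginary units of $\HH=\R^4$, and let $x\colon\sphe^3\to\HH$ be the inclusion. The vector fields $E_a=x\qi_a$ form an orthonormal frame, which we declare to be positive. If $\theta^a$ is the dual coframe, then $\theta:=\bar x\,dx=\sum_a\qi_a\theta^a$. Wedge products of $\HH$-valued forms use quaternion multiplication. We have
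\begin{equation}\label{eq:MC}
d\theta=-\theta\wedge\theta=-2\,{*\theta}.
\end{equation}
For $\HH$-valued forms $\alpha$ and $\beta$ with real components $\alpha^m$ and $\beta^m$, put
\[
\alpha\cdot\beta=\sum_{m=0}^3\alpha^m\wedge\beta^m .
\]
This real form is unchanged when $\alpha$ and $\beta$ are both multiplied on the left by the same function of unit length.

For an immersion $f\colon\Sigma\to\sphe^3$, let $N$ be the unit normal such that $(N,df(e_1),df(e_2))$ is positive whenever $(e_1,e_2)$ is a positive orthonormal frame of $\Sigma$. Define the shape operator by $dN=df\circ A$, and put $H=\tr A$. For a vector field $Y$ on $\Sigma$, the Gauss formula reads
\begin{equation}\label{eq:gauss}
d\big(df(Y)\big)=df(\nabla Y)-\inner{A\,\cdot,Y}N-\inner{\cdot,Y}f.
\end{equation}
Put $\vartheta=\bar f\,df$ and $n=\bar fN$. The imaginary units $u_j=\vartheta(e_j)$ satisfy $u_1u_2=n$. Evaluating on $(e_1,e_2)$, we find for every symmetric endomorphism $B$ of $T\Sigma$ that
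\begin{equation}\label{eq:trace}
\vartheta\wedge(\vartheta\circ B)=(\tr B)\,n\,dA,
\end{equation}
where $dA$ is the area form.

\begin{definition}
A smooth $\HH$-valued $1$-form $\xi$ on $\Sigma$ is \emph{admissible} for $f$ if $d\xi=0$ and $df\wedge\xi=0$.
\end{definition}

If $\xi$ is admissible, then $d(f\xi)=df\wedge\xi=0$. Locally $\xi=d\mu$, and the condition $df\wedge d\mu=0$ is equivalent to the boundary Dirac equation $u_1\,d\mu(e_1)+u_2\,d\mu(e_2)=0$.

\subsection{The Seifert form}\label{subsec:seifert}
Let $f$ be an embedding, and identify $\Sigma$ with its image. It divides $\sphe^3$ into two compact domains $\Omega_+$ and $\Omega_-$. We label them so that $N$ points out of $\Omega_+$. Then $\partial\Omega_\pm=\pm\Sigma$ as oriented manifolds. By the Mayer--Vietoris sequence, every $a\in H^1(\Sigma;\R)$ can be written uniquely as $a=a_+-a_-$, where $a_\pm$ is the restriction of a class on $\Omega_\pm$.

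\begin{definition}
The \emph{Seifert form} of $f$ is $\Sf_f(a)=\int_\Sigma a_+\wedge a_-$. For a closed $\HH$-valued form $\xi$, we put $\Sf_f(\xi)=\sum_{m=0}^3\Sf_f([\xi^m])$.
\end{definition}

By the isotopy extension theorem, $\Sf_f$ depends only on the isotopy class of $f$. Quaternion conjugation reverses the orientation of $\sphe^3$, so it exchanges the roles of $\Omega_+$ and $\Omega_-$. Hence
\begin{equation}\label{eq:mirror}
\Sf_{\bar f}=-\Sf_f,\qquad\text{while}\qquad \Sf_f(\bar\xi)=\Sf_f(\xi).
\end{equation}
Suppose that $a$ is Poincar\'e dual to a simple closed curve $\gamma$. The cycles dual to $a_\pm$ bound in $\Omega_\pm$, and this gives the classical formula
\begin{equation}\label{eq:link}
\Sf_f(a)=\pm\lk(\gamma,\gamma^+),
\end{equation}
where $\gamma^+$ is the push-off of $\gamma$ along $N$.

\begin{definition}
Let $\xi$ be a closed $\HH$-valued $1$-form on $\Sigma$. A \emph{closed form with jump $\xi$} is a pair $\eta=(\eta_+,\eta_-)$ of closed $\HH$-valued $1$-forms on $\Omega_\pm$, smooth up to the boundary, whose pullbacks to $\Sigma$ satisfy $\eta_+-\eta_-=\xi$. We also regard $\eta$ as a bounded form on $\sphe^3$.
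\end{definition}

\begin{lemma}\label{lem:jump}
For every closed $\xi$ there is a closed form $\eta$ with jump $\xi$. Every such $\eta$ satisfies
\[
\int_\Sigma\xi\cdot\eta_+=\Sf_f(\xi).
\]
\end{lemma}

\begin{proof}
Choose closed forms $\eta_\pm$ on $\Omega_\pm$ whose classes restrict to $[\xi]_\pm$. Then $\xi-(\eta_+-\eta_-)=d\mu$ for a smooth function $\mu$ on $\Sigma$. Extend $\mu$ to $\Omega_+$ and add its differential to $\eta_+$. This proves existence. Since $\eta_+\cdot\eta_+=0$, we have $\xi\cdot\eta_+=-\eta_-\cdot\eta_+=\eta_+\cdot\eta_-$ on $\Sigma$, which gives the formula.
\end{proof}

\subsection{The spinor of a Bonnet pair}
Let $f_1,f_2\colon\Sigma\to\sphe^3$ be immersions with the same induced metric. There is a unique smooth map $R\colon\Sigma\to SO(4)$ with
\[
Rf_2=f_1,\qquad R\,df_2=df_1,\qquad RN_2=N_1 .
\]
If $R$ is constant, then $f_1$ and $f_2$ are congruent. We say that $R$ \emph{lifts} if there are smooth maps $\kappa,\lambda\colon\Sigma\to\sphe^3$ with $Rv=\kappa v\bar\lambda$ for all $v\in\HH$. This holds exactly when $R$ induces the zero map from $H_1(\Sigma;\Z)$ to $\pi_1(SO(4))=\Z/2$. The next lemma is standard; compare \cite{PinkallReg}.

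\begin{lemma}\label{lem:lift}
If $f_1$ and $f_2$ are embeddings and $\Sf_{f_1}-\Sf_{f_2}$ is even on integral classes, then $R$ lifts.
\end{lemma}

\begin{proof}
Let $\gamma$ be a simple closed curve of unit speed on $\Sigma$, and let $J$ be the rotation by $\pi/2$ in $T\Sigma$. Along $\gamma$ we have $R=F_1F_2^{-1}$, where
\[
F_j=\big(f_j,\,N_j,\,df_j(\dot\gamma),\,df_j(J\dot\gamma)\big)
\]
is the loop in $SO(4)$ defined by the framed knot $f_j\circ\gamma$. Crossing changes and isotopies turn any framed knot into a framed round circle. They preserve both the homotopy class of the loop and the parity of the self-linking number. On a round circle, adding one twist to the framing changes both. So the class of $F_j$ is determined by the parity of the self-linking number. By \eqref{eq:link}, $F_1$ and $F_2$ are homotopic. Simple closed curves generate $H_1(\Sigma;\Z)$, and the lemma follows.
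\end{proof}

The following computation is a spherical version of one in \cite{KPP}.

\begin{proposition}\label{prop:spinor}
Suppose that $R$ lifts. Then $df_1\,\lambda=\kappa\,df_2$, and
\begin{equation}\label{eq:bdirac}
df_1\wedge d\lambda=\tfrac12(H_1-H_2)\,f_1\lambda\,dA .
\end{equation}
Moreover, if one of $\kappa$ and $\lambda$ is constant, then so is the other.
\end{proposition}

\begin{proof}
The first identity restates $R\,df_2=df_1$. Put $\Theta=dR\,R^{-1}$ and $B=A_1-A_2$. We differentiate the three relations that define $R$. The two immersions induce the same connection on $\Sigma$, so \eqref{eq:gauss} gives
\begin{equation}\label{eq:Theta}
\Theta f_1=0,\qquad \Theta\,df_1(Y)=-\inner{B\,\cdot,Y}N_1,\qquad \Theta N_1=df_1\circ B .
\end{equation}
On the other hand, $\Theta v=d\kappa\,\bar\kappa\,v-v\beta$, where $\beta=d\lambda\,\bar\lambda$ is imaginary. The first equation in \eqref{eq:Theta} gives $d\kappa\,\bar\kappa=f_1\beta\bar f_1$. This proves the last assertion. It also shows that
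\[
\Theta(f_1w)=f_1(\beta w-w\beta)=2f_1(\beta\times w)\qquad\text{for imaginary }w.
\]
Let $\vartheta$ and $n$ refer to $f_1$. By the second equation in \eqref{eq:Theta}, $\beta\times\vartheta(Y)$ is parallel to $n$ for every $Y$. So $\beta$ is orthogonal to $n$, and the two anticommute. The third equation becomes $2\beta n=\vartheta\circ B$, that is, $\beta=-\frac12(\vartheta\circ B)\,n$. By \eqref{eq:trace},
\[
\vartheta\wedge\beta=-\tfrac12(\tr B)\,n^2\,dA=\tfrac12(H_1-H_2)\,dA .
\]
Multiplying by $f_1$ on the left and by $\lambda$ on the right gives \eqref{eq:bdirac}.
\end{proof}

\section{The Dirac equation with a prescribed jump}\label{sec:dirac}

\subsection{Analytic preliminaries}
For an $\HH$-valued $1$-form $\eta=\sum_a\eta_a\theta^a$ on $\sphe^3$, put $\cl(\eta)=\sum_a\qi_a\eta_a$. Equivalently, $*\theta\wedge\eta=\cl(\eta)\,dvol$. For a function $\Phi\colon\sphe^3\to\HH$, define
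\[
D\Phi=\cl(d\Phi)=\sum_a\qi_aE_a\Phi .
\]
This operator is elliptic. It is formally self-adjoint for the real $L^2$ inner product, because the $E_a$ are divergence free and multiplication by $\qi_a$ is skew. In a trivialization of the spinor bundle by Killing spinors, $D-\frac32$ is the spin Dirac operator.

\begin{lemma}\label{lem:kernel}
The kernel of $D$ consists of the constant functions.
\end{lemma}

\begin{proof}
We have $[E_1,E_2]=2E_3$ and its cyclic permutations. Hence $D^2=\Delta+2D$, where $\Delta=-\sum_aE_a^2$ is the Laplacian. If $D\Phi=0$, then $\Delta\Phi=0$, so $\Phi$ is constant.
\end{proof}

\begin{lemma}\label{lem:algebra}
If $\cl(\eta)=0$, then $\theta\wedge\eta=-{*\eta}$. In particular,
\[
\eta\cdot(\theta\wedge\eta)=-|\eta|^2\,dvol\qquad\text{and}\qquad|\theta\wedge\eta|=|\eta|.
\]
\end{lemma}

\begin{proof}
The coefficient of $\theta^1\wedge\theta^2$ in $\theta\wedge\eta$ is $\qi_1\eta_2-\qi_2\eta_1$. This equals $-\eta_3-\qi_3\cl(\eta)$. The other coefficients follow by cyclic permutation.
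\end{proof}

The next lemma is the bound of helicity by energy \cite{Arnold}, with the sharp constant for $\sphe^3$.

\begin{lemma}\label{lem:helicity}
Let $\alpha$ be an $\HH$-valued $1$-form on $\sphe^3$ such that $\alpha$ and its distributional derivative $d\alpha$ are in $L^2$. Then
\[
\Big|\int_{\sphe^3}\alpha\cdot d\alpha\Big|\le\tfrac12\norm{d\alpha}_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
It is enough to treat real forms. The exact part in the Hodge decomposition of $\alpha$ contributes to neither side. So we may assume that $\alpha$ is coclosed, and then it lies in the Sobolev space $W^{1,2}$. The Bochner formula and the pointwise inequality $|\nabla\alpha|^2\ge\frac12|d\alpha|^2$ give
\[
\norm{d\alpha}^2=\norm{\nabla\alpha}^2+2\norm{\alpha}^2\ge\tfrac12\norm{d\alpha}^2+2\norm{\alpha}^2 .
\]
Thus $\norm{\alpha}\le\frac12\norm{d\alpha}$, and the Cauchy--Schwarz inequality finishes the proof.
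\end{proof}

\subsection{Solvability}

\begin{proposition}\label{prop:solve}
Let $\xi$ be admissible for an embedding $f$, and let $\eta^0$ be a closed form with jump $\xi$. Then there is $\Phi\in W^{1,2}(\sphe^3;\HH)$ with $\cl(\eta^0+d\Phi)=0$.
\end{proposition}

\begin{proof}
The operator $D\colon W^{1,2}\to L^2$ is Fredholm, and its range is the orthogonal complement of its kernel. So either $D\Phi=-\cl(\eta^0)$ has a solution, or some element of $\ker D$ pairs nontrivially with $\cl(\eta^0)$. In the second case that element is constant by Lemma \ref{lem:kernel}, and so $\int\cl(\eta^0)\,dvol\ne0$. However, \eqref{eq:MC} and Stokes's theorem on $\Omega_\pm$ give
\[
\int_{\sphe^3}\cl(\eta^0)\,dvol=-\frac12\sum_\pm\int_{\Omega_\pm}d(\theta\wedge\eta^0_\pm)=-\frac12\int_\Sigma\bar f\,df\wedge\xi=0 .
\]
Hence the first case holds.
\end{proof}

\section{The period inequality and rigidity}\label{sec:rigidity}

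\subsection{The period inequality}
The next identity takes the place of the usual Weitzenb\"ock formula with boundary. The expression $\eta\cdot(\theta\wedge\eta)$ in it is of the type used by Nester \cite{Nester}. Period terms like those below also appear in the helicity of fields on multiply connected domains; see \cite{CP}.

\begin{proposition}\label{prop:identity}
Let $\xi$ be admissible for an embedding $f$. Every closed form $\eta$ with jump $\xi$ satisfies
\begin{equation}\label{eq:estimate}
\Sf_f(\xi)-\Sf_f(f\xi)\ \ge\ -\int_{\sphe^3}\eta\cdot(\theta\wedge\eta)-\tfrac12\norm{\theta\wedge\eta}^2_{L^2}.
\end{equation}
\end{proposition}

\begin{proof}
Since $f\xi$ is closed, Lemma \ref{lem:jump} provides a closed form $\zeta$ with jump $f\xi$. Put
\[
\alpha_\pm=x\eta_\pm-\zeta_\pm\qquad\text{on }\Omega_\pm .
\]
The forms $\alpha_+$ and $\alpha_-$ have the same pullback to $\Sigma$. So the distributional derivative of $\alpha$ has no part concentrated on $\Sigma$, and
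\[
d\alpha=dx\wedge\eta=x\,\theta\wedge\eta .
\]
In particular, $|d\alpha|=|\theta\wedge\eta|$ and $(x\eta)\cdot d\alpha=\eta\cdot(\theta\wedge\eta)$. On each side we have $-\zeta_\pm\cdot d\alpha_\pm=d(\zeta_\pm\cdot\alpha_\pm)$. By Stokes's theorem and Lemma \ref{lem:jump},
\begin{align*}
-\int_{\sphe^3}\zeta\cdot d\alpha&=\int_\Sigma(\zeta_+-\zeta_-)\cdot\alpha_+=\int_\Sigma(f\xi)\cdot(f\eta_+-\zeta_+)\\
&=\int_\Sigma\xi\cdot\eta_+-\int_\Sigma(f\xi)\cdot\zeta_+=\Sf_f(\xi)-\Sf_f(f\xi).
\end{align*}
Therefore
\[
\int_{\sphe^3}\alpha\cdot d\alpha=\int_{\sphe^3}\eta\cdot(\theta\wedge\eta)+\Sf_f(\xi)-\Sf_f(f\xi).
\]
Now apply Lemma \ref{lem:helicity} to the left-hand side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:period-intro}]
Choose a closed form $\eta^0$ with jump $\xi$. Let $\Phi$ be given by Proposition \ref{prop:solve}, and put $\eta=\eta^0+d\Phi$. Take smooth functions $\Phi_k$ that converge to $\Phi$ in $W^{1,2}$. Each $\eta^0+d\Phi_k$ is a closed form with jump $\xi$, so it satisfies \eqref{eq:estimate}. The right-hand side of \eqref{eq:estimate} is continuous in $L^2$, so the estimate holds for $\eta$ as well. Since $\cl(\eta)=0$, Lemma \ref{lem:algebra} gives
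\begin{equation}\label{eq:quant}
\Sf_f(\xi)-\Sf_f(f\xi)\ \ge\ \norm{\eta}^2_{L^2}-\tfrac12\norm{\eta}^2_{L^2}=\tfrac12\norm{\eta}^2_{L^2}.
\end{equation}
It remains to see that $\eta\ne0$. For every smooth real $1$-form $\phi$ on $\sphe^3$, Stokes's theorem gives
\[
\int_{\sphe^3}\eta\wedge d\phi=\int_{\sphe^3}\eta^0\wedge d\phi=-\int_\Sigma\xi\wedge\phi .
\]
So $\eta=0$ would imply $\xi\equiv0$.
\end{proof}

\subsection{Proof of the main theorem}
We prove the following more precise statement.

\begin{theorem}\label{thm:indefinite}
Let $f_1,f_2\colon\Sigma\to\sphe^3$ be embeddings with the same induced metric and the same mean curvature. Suppose that $R$ lifts and is not constant. Then $\omega=df_1\,\lambda=\kappa\,df_2$ is closed, and
\begin{equation}\label{eq:signs}
\Sf_{f_1}(\omega)<0<\Sf_{f_2}(\omega).
\end{equation}
Moreover, the form $\Sf_{f_1}-\Sf_{f_2}$ takes both signs.
\end{theorem}

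\begin{proof}
By Proposition \ref{prop:spinor}, neither $\kappa$ nor $\lambda$ is constant, and $df_1\wedge d\lambda=0$. So $d\omega=-df_1\wedge d\lambda=0$, and $d\lambda$ is admissible for $f_1$. The form $d\lambda$ is exact, and $f_1\,d\lambda=d(f_1\lambda)-\omega$. Theorem \ref{thm:period-intro} gives
\[
0=\Sf_{f_1}(d\lambda)>\Sf_{f_1}(f_1\,d\lambda)=\Sf_{f_1}(\omega).
\]

Next, $\bar\omega=d\bar f_2\,\bar\kappa$ is closed, which means that $d\bar f_2\wedge d\bar\kappa=0$. So $d\bar\kappa$ is admissible for the embedding $\bar f_2$. Also $\bar f_2\,d\bar\kappa=d(\bar f_2\bar\kappa)-\bar\omega$. Theorem \ref{thm:period-intro} and \eqref{eq:mirror} give
\[
0=\Sf_{\bar f_2}(d\bar\kappa)>\Sf_{\bar f_2}(\bar\omega)=-\Sf_{f_2}(\omega).
\]
This proves \eqref{eq:signs}. It follows that $\Sf_{f_1}-\Sf_{f_2}$ is negative on at least one of the four classes $[\omega^m]$. Exchanging $f_1$ and $f_2$ replaces $R$ by $R^{-1}$, which also lifts. So $\Sf_{f_1}-\Sf_{f_2}$ also takes a positive value.
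\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Isotopic embeddings have the same Seifert form, so $(i)$ implies $(ii)$. Assume $(ii)$. By Lemma \ref{lem:lift}, $R$ lifts. Since $\Sf_{f_1}-\Sf_{f_2}$ is semidefinite, Theorem \ref{thm:indefinite} shows that $R$ is constant. Hence $f_1=R\circ f_2$.
\end{proof}

\section{Embedded Bonnet pairs}\label{sec:examples}

A surface that is invariant under screw motions has, locally, a Bonnet mate obtained by reversing the direction of the orbits. For helicoidal surfaces in $\R^3$, see Roussos \cite{Roussos}. In $\sphe^3$ this construction can be made to close up. We use the Hopf tori of Pinkall \cite{PinkallHopf}.

\begin{proof}[Proof of Theorem \ref{thm:examples}]
Let $c$ be a real analytic simple closed curve in $\sphe^2$ that bisects the area and is not a great circle. For instance, let the latitude be $\frac12\sin2\varphi$, where $\varphi$ is the longitude.

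Consider the Hopf fibration whose fibers are the circles $t\mapsto e^{\qi_1t}x$. Let $h(s)$ be a horizontal lift of $c$, parametrized by arclength, and let $L$ be the length of the lift of one turn of $c$. The holonomy angle is half the enclosed area \cite{PinkallHopf}. Here it equals $\pi$, so $h(s+L)=-h(s)$. Therefore
\[
f_1(t,s)=e^{\qi_1t}h(s)
\]
is an embedding of $\R^2/\Lambda$, where $\Lambda$ is generated by $(2\pi,0)$ and $(\pi,L)$.

The induced metric is $dt^2+ds^2$, and $e^{\qi_1t}\qi_1h'(s)$ is a unit normal. Up to an overall sign, the second fundamental form is
\[
I\!I_1=2\,dt\,ds+k(s)\,ds^2,\qquad k=\inner{h'',\qi_1h'} .
\]
The function $k$ is twice the geodesic curvature of $c$, up to sign. It does not vanish identically, and its integral is zero by the Gauss--Bonnet theorem. So the mean curvature $\pm k$ is not constant.

The reflection $\sigma(t,s)=(-t,s)$ preserves $\Lambda$, so it is an isometry of the torus. Define the embedding
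\[
f_2=\overline{f_1\circ\sigma},\qquad\text{that is,}\qquad f_2(t,s)=\overline{h(s)}\,e^{\qi_1t}.
\]
It induces the same metric as $f_1$. Both $\sigma$ and conjugation reverse orientation, so $N_2=\overline{N_1\circ\sigma}$. Hence, with the same overall sign as before,
\[
I\!I_2=\sigma^*I\!I_1=-2\,dt\,ds+k(s)\,ds^2 .
\]
Thus $H_1=H_2$. If $f_1=R\circ f_2$ for some $R\in O(4)$, then $I\!I_2=\pm I\!I_1$. This is impossible because $k\not\equiv0$.
\end{proof}

\begin{remark}
The two images are mirror images of each other, although the isometry between them that preserves the mean curvature is not induced by any isometry of $\sphe^3$. We do not determine whether there are embedded Bonnet pairs in $\sphe^3$ whose images are different up to reflection.
\end{remark}

\section{Applications of the period inequality}\label{sec:applications}

\subsection{Isothermic surfaces}
A trace-free symmetric tensor $B$ on a surface satisfies the Codazzi equation exactly when $\dive B=0$, that is, when it is the real part of a holomorphic quadratic differential. If a nonzero such $B$ commutes with $A$, the surface is isothermic.

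\begin{proposition}\label{prop:isothermic}
Let $f\colon\Sigma\to\sphe^3$ be an embedding. Let $B\not\equiv0$ be a trace-free symmetric Codazzi tensor that commutes with $A$, and put $\tau=df\circ B$. Then $\tau$, $\bar f\tau$ and $f\bar\tau$ are closed, and
\[
\Sf_f(\bar f\tau)>\Sf_f(\tau)>\Sf_f(f\bar\tau).
\]
In particular, $\bar f\tau-f\bar\tau$ is not exact.
\end{proposition}

\begin{proof}
We compute $d\tau$ from \eqref{eq:gauss}. Its tangential part vanishes by the Codazzi equation for $B$. Its component along $N$ vanishes because $AB=BA$, and its component along $f$ vanishes because $B$ is symmetric. So $\tau$ is closed.

We have $df=f\vartheta$ and $\tau=f\,(\vartheta\circ B)$. Hence $d\bar f=-\vartheta\bar f$ and $\bar\tau=-(\vartheta\circ B)\bar f$. By \eqref{eq:trace}, $\vartheta\wedge(\vartheta\circ B)=0$. It follows that
\[
df\wedge\bar\tau=0,\qquad d(\bar f\tau)=d\bar f\wedge\tau=0,\qquad df\wedge\bar f\tau=0 .
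\]
So $\bar f\tau$ and $\bar\tau$ are both admissible. Apply Theorem \ref{thm:period-intro} to each of them, and use $\Sf_f(\bar\tau)=\Sf_f(\tau)$.
\end{proof}

\subsection{Alexandrov's theorem across the ideal boundary}
On each component of $\{u\ne0\}$, the metric $u^{-2}g_{\sphe^3}$ is hyperbolic. The mean curvature of $\Sigma$ in this metric, with respect to the unit normal $uN$, is $uH-2\inner{N,e}$.

\begin{proof}[Proof of Theorem \ref{thm:alex-intro}]
Let $f$ be the inclusion of $\Sigma$. After a rotation we may assume $e=1$, so that $u=\operatorname{Re}f$. Let $\mathring A=A-\frac H2\,\mathrm{id}$. Since $\nabla\inner{N,e}=A\nabla u$, differentiating the hypothesis gives
\begin{equation}\label{eq:diffH}
u\nabla H=2\mathring A\,\nabla u .
\end{equation}
Along $\{u=0\}$ we have $\nabla u\ne0$ by transversality. There the trace-free symmetric endomorphism $\mathring A$ has a kernel, so it vanishes. Hence $B=\mathring A/u$ extends smoothly to $\Sigma$. It is trace-free and commutes with $A$, and \eqref{eq:diffH} becomes $\nabla H=2B\nabla u$. The Codazzi equation for $A$ gives
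\[
u\dive B+B\nabla u=\dive\mathring A=\tfrac12\nabla H=B\nabla u .
\]
So $\dive B=0$.

Put $\tau=df\circ B$. Then $u\tau=dN-\frac H2\,df$ and $\operatorname{Re}\tau=du\circ B=\frac12\,dH$. Using $\bar f=2u-f$ and $\bar\tau=2\operatorname{Re}\tau-\tau$, we obtain
\[
\bar f\tau-f\bar\tau=2\,(u\tau-f\operatorname{Re}\tau)=d\,(2N-Hf).
\]
This form is exact, so $B\equiv0$ by Proposition \ref{prop:isothermic}. Thus $\Sigma$ is totally umbilic, and it is a round sphere.
\end{proof}

\begin{corollary}
Let $\Sigma\subset\sphe^3$ be a closed connected embedded Willmore surface. Suppose that some nonempty open subset of $\Sigma$ is isothermic and free of umbilics. Then $\Sigma$ is M\"obius equivalent to a minimal surface of $\sphe^3$. If $\Sigma$ is a torus, it is M\"obius equivalent to the Clifford torus.
\end{corollary}

\begin{proof}
By Thomsen's theorem \cite{Thomsen}, an isothermic Willmore surface without umbilics is locally M\"obius equivalent to a minimal surface in a space form. So an open subset of $\Sigma$ is minimal for a metric $(a+\inner{x,e})^{-2}g_{\sphe^3}$, where $(a,e)\in\R\times\R^4$ is nonzero. On that subset,
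\begin{equation}\label{eq:thomsen}
(a+\inner{f,e})H-2\inner{N,e}=0 .
\end{equation}
Willmore surfaces are real analytic, so \eqref{eq:thomsen} holds on all of $\Sigma$. The M\"obius group acts on $(a,e)$ by Lorentz transformations, and there are three cases.

If $|a|>|e|$, we may take $e=0$. Then $\Sigma$ is minimal in $\sphe^3$.

If $|a|<|e|$, we may take $a=0$ and $|e|=1$. At points of $\Sigma$ on the equator, \eqref{eq:thomsen} gives $\inner{N,e}=0$. So $\Sigma$ is transverse to the equator, and it is a round sphere by Theorem \ref{thm:alex-intro}.

If $|a|=|e|$, project stereographically from the unique zero $p$ of $a+\inner{x,e}$. The image of $\Sigma\setminus\{p\}$ is a proper minimal surface in $\R^3$, so it is noncompact and $p\in\Sigma$. Since $\Sigma$ is smooth and embedded at $p$, the image has density one at infinity. By the monotonicity formula it is a plane, and again $\Sigma$ is a round sphere.

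The last two cases contradict the existence of a point that is not umbilic. The statement about tori follows from Brendle's theorem \cite{Brendle} that the Clifford torus is the only embedded minimal torus in $\sphe^3$, up to congruence.
\end{proof}

\end{document}
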